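\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\Q{\mathcal{Q}}
\def\rank{\operatorname{rank}}
\def\codim{\operatorname{codim}}
\def\mass{\operatorname{mass}}
\def\err{{\mathrm{err}}}
\def\unf{{\mathrm{unf}}}
\def\eps{\varepsilon}

\begin{document}

\title[The sharp exponent for length 4 progressions]{Progressions of length 4 in finite field geometries: the sharp exponent for the codimension}
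\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p\geq 5$. Green and Tao proved that a subset of $\F_p^n$ of density $\alpha$ has 4-term progression density at least $\alpha^4-\eps$ on some affine subspace of codimension $O_p(\eps^{-2^{20}})$. We reduce the codimension to $O_{p,\sigma}((\alpha^2/\eps)^{1+\sigma})$ for every $\sigma>0$, and for $\alpha\leq 1/2$ we construct sets that require codimension $\gg\alpha^4/\eps$. The correct exponent of $1/\eps$ is therefore $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $r_k(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no non-trivial $k$-term arithmetic progression. For $F=\F_p$, define $r_k(F^n)$ in the same way and put $N:=|F^n|$. The following are among the quantitative forms of Szemer\'edi's theorem.
\begin{enumerate}
\item Ellenberg and Gijswijt \cite{EG} proved that $r_3(F^n)\ll N^{1-c_F}$, and Kelley and Meka \cite{KM} that $r_3(N)\ll Ne^{-(\log N)^c}$.
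\item Green and Tao proved that $r_4(F^n)\ll_F N(\log N)^{-2^{-22}}$ in \cite{GT}, and that $r_4(N)\ll N(\log N)^{-c}$ in \cite{GT3}.
\item Leng, Sah and Sawhney \cite{LSS} proved that $r_k(N)\ll Ne^{-(\log\log N)^{c_k}}$. A recent preprint of OpenAI \cite{OAI} announces quasipolynomial bounds for $r_k(N)$ for every $k$.
\end{enumerate}

The main theorem of \cite{GT} says more than that progressions exist: it finds a large affine subspace on which there are almost as many as in a random set. If $W$ is a coset of a linear subspace $\dot W$, write
\[ T_W(f_0,f_1,f_2,f_3):=\E_{x\in W,h\in\dot W}f_0(x)f_1(x+h)f_2(x+2h)f_3(x+3h)\]
and $T_W(f):=T_W(f,f,f,f)$. Let $D_F(\alpha,\eps)$ be the least $D$ such that, for every $n$ and every $A\subseteq F^n$ of density at least $\alpha$, some affine subspace $W$ of codimension at most $D$ satisfies
\[ T_W(1_A)\geq\alpha^4-\eps.\]
Only the range $\eps\leq\alpha^4$ is of interest. The finiteness of $D_F$ goes back to work of Green and Tao presented in \cite{montreal}, modelled on a theorem of Bergelson, Host and Kra \cite{BHK}. Theorem 1.1 of \cite{GT} is the bound $D_F(\alpha,\eps)\ll_F\eps^{-2^{20}}$. The polynomial inverse theorem of Gowers, Green, Manners and Tao \cite{GGMT} can now be used in that argument, but by itself it gives only an unspecified exponent. We determine the exponent.

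\begin{theorem}\label{main}
Let $F=\F_p$ with $p\geq5$, and let $\sigma>0$. If $0<\alpha\leq1$ and $0<\eps\leq\alpha^4$, then
\[ D_F(\alpha,\eps)\ll_{F,\sigma}(\alpha^2/\eps)^{1+\sigma}.\]
\end{theorem}

\begin{theorem}\label{lower}
Let $F=\F_p$ with $p\geq5$. If $0<\alpha\leq\frac12$ and $0<\eps\leq2^{-30}\alpha^4$, then $D_F(\alpha,\eps)\geq2^{-30}\alpha^4/\eps$.
\end{theorem}

Thus $D_F(\alpha,\eps)=\eps^{-1+o(1)}$ as $\eps\to0$, for each fixed $\alpha\leq\frac12$. In particular the codimension cannot be polylogarithmic in $1/\eps$, however small $r_4(F^n)$ may be. Three-term progressions behave differently. If $A$ has density $\beta\geq\alpha$ and 3-term progression density below $\alpha^3-\eps$, then Meshulam's argument \cite{Mesh} gives a hyperplane on which $\beta^3-\alpha^3+\eps$ has grown by a factor of at least $1+\alpha$. Codimension $O(\alpha^{-1}\log(2/\eps))$ therefore suffices in that case.

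Two gaps remain. We have not been able to decide whether the factor $\eps^{-o(1)}$ is needed, and the two theorems differ in their dependence on $\alpha$. That dependence is what matters for $r_4(F^n)$, so the following by-product is presumably far from the truth.

\begin{corollary}
For $p\geq5$ we have $r_4(F^n)\ll_F N(\log N)^{-1/2+o(1)}$.
\end{corollary}

\begin{proof}
Let $A$ have density $\alpha$ and no non-trivial progression, so that $T_W(1_A)\leq1/|W|$ for every $W$. Theorem \ref{main} with $\eps=\alpha^4/2$ gives a subspace of codimension $O_{F,\sigma}(\alpha^{-2-2\sigma})$ with at most $2\alpha^{-4}$ points. Hence $n\ll_{F,\sigma}\alpha^{-2-2\sigma}$.
\end{proof}

\section{Notation and a plan of the proof}\label{outline-sec}

We fix $p$ and $0<\sigma<1/100$, and allow all constants to depend on them. Theorem \ref{main} reduces to the following statement about functions with no density increment.

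\begin{proposition}\label{key}
Let $\delta>0$ be sufficiently small, let $W_0$ be an affine space, and let $f:W_0\to[0,1/\delta]$ have mean $a$. Suppose that
\[ \|f\|_{L^2(W)}\leq1\quad\text{and}\quad(\E_Wf)^4\leq a^4+\delta\]
for every affine subspace $W\subseteq W_0$ of codimension at most $\delta^{-1-10\sigma}$. Then $T_W(f)\geq a^4-\delta$ for some such $W$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{main}]
Let $c\leq\frac14$ be a small positive constant. Put $\eps_j:=(1+4c)^j\eps$ and $\alpha_j:=(\alpha^4-\eps+\eps_j)^{1/4}$, so that $\eps_j\leq\alpha_j^4$. Suppose that $A$ has density at least $\alpha_j$ on an affine space $W_j$, as it does on $W_0=F^n$. Let $f$ be the multiple of $1_A$ with mean $a=(\alpha_j/2)^{1/2}$ on $W_j$, and let $\delta:=c\eps_j/\alpha_j^2\leq c\alpha_j^2$. Then $f\leq(2\alpha_j)^{-1/2}1_A\leq1/\delta$.

If $(\E_Wf)^4>a^4+\delta$ for some $W\subseteq W_j$ of codimension at most $\delta^{-1-10\sigma}$, then $A$ has density at least $\alpha_{j+1}$ on $W$, and we continue with $W_{j+1}:=W$. Otherwise $\E_Wf\leq2a$, and hence $\|f\|_{L^2(W)}\leq1$, for all such $W$. The proposition then supplies $W$ with
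\[ T_W(1_A)\geq4\alpha_j^2(a^4-\delta)\geq\alpha_j^4-\eps_j=\alpha^4-\eps.\]
The process stops because densities are at most $1$. Since $\alpha_j^4\leq\alpha^4\eps_j/\eps$, we have $\alpha_j^2/\eps_j\leq(1+4c)^{-j/2}\alpha^2/\eps$. The total codimension is therefore $O((\alpha^2/\eps)^{1+10\sigma})$, and $\sigma$ is arbitrary.
\end{proof}

As in \cite{GT}, we approximate $f$ by a quadratically structured function and use the positivity found in \cite{BHK}. A high-rank quadratic factor is too expensive for us, so the approximant is instead a sum $\sum_qg_qe(q)$, where the quadratics $q$ have high-rank differences and each $g_q$ has polynomially many frequencies. In \S\ref{u3-sec} we prove a counting estimate for the remainder which loses nothing in the exponent, and in \S\ref{kvn-sec} we construct the approximant.

We also cannot afford to make the $g_q$ constant. Instead we sample about $1/\delta$ of their frequencies and pass to a random coset of the annihilator. In \S\ref{random-sec} we show that the sample generates each relevant frequency from boundedly many elements, if it generates it at all, and that uniform functions stay uniform on the coset. In \S\ref{count-sec} we use this to show that the positive terms in the count of progressions outweigh the others on average. Appendix \ref{lower-sec} proves Theorem \ref{lower}. Random samples of a spectrum appear in work of Bateman and Katz \cite{BK}, and our use of them is close in spirit to the pinning lemma of Montanari \cite{Mon}.

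\emph{Notation.} Put $L:=\log(1/\delta)$. We write $Y\lesssim Z$ for $Y\leq L^{O(1)}Z$, and call a quantity \emph{negligible} if it is $O_\kappa(\delta^\kappa)$ for every $\kappa$. For $t\in F$ let $e(t):=e^{2\pi it/p}$. If $G$ is a vector space with dual $G^*$, then $\hat g(\xi):=\E_xg(x)e(-\xi x)$ for $\xi\in G^*$. Norms on $G$ use the uniform probability measure. With $\Delta_hg(x):=g(x+h)\overline{g(x)}$, the Gowers norms are given by $\|g\|_{U^d}^{2^d}=\E\Delta_{h_1}\cdots\Delta_{h_d}g(x)$; thus $\|g\|_{U^2}^4=\sum_\xi|\hat g(\xi)|^4$.

A \emph{quadratic} is a polynomial $q:G\to F$ of degree at most $2$. It determines a linear map $\partial q:G\to G^*$ by $q(x+s)-q(x)=\partial q(s)x+q(s)-q(0)$, and $\rank q$ is the rank of this map. We use the Gauss sum bound $|\E e(q)|\leq p^{-\rank(q)/2}$. Finally, put
\[ g^q:=g\,e(-q),\qquad\mass_M(g):=\max_{|S|\leq M}\sum_{\xi\in S}|\hat g(\xi)|^2.\]
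All of this transfers to affine spaces on choosing an origin.

\section{Progressions of length 4 and quadratic phases}\label{u3-sec}

Fourier inversion gives
\begin{equation}\label{fourier}
T_G(f_0,f_1,f_2,f_3)=\sum\hat f_0(\zeta_0)\hat f_1(-3\zeta_1)\hat f_2(3\zeta_2)\hat f_3(-\zeta_3),
\end{equation}
where the sum is over arithmetic progressions $(\zeta_0,\dots,\zeta_3)$ in $G^*$. Any two terms determine the progression, so for $\{i,j,k,l\}=\{0,1,2,3\}$ we have
\begin{equation}\label{u2}
|T_G(f_0,f_1,f_2,f_3)|\leq\|\hat f_i\|_{\ell^1}\|f_j\|_{U^2}\|f_k\|_2\|f_l\|_2.
\end{equation}
Since third differences of a quadratic vanish,
\begin{equation}\label{twist}
T_G(f_0,f_1,f_2,f_3)=T_G(f_0^q,f_1^{-3q},f_2^{3q},f_3^{-q}).
\end{equation}

\begin{theorem}[{\cite[Corollary 1.2]{GGMT}}]\label{inverse}
If $|g|\leq1$ and $\|g\|_{U^3(G)}\geq\eta$, where $0<\eta\leq\frac12$, then $|\E\,g\,e(-q)|\gg\eta^{O(1)}$ for some quadratic $q$.
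\end{theorem}

We need a decomposition of the type introduced by Gowers and Wolf \cite{GW}.

\begin{lemma}\label{decomp}
Let $f:G\to\R$ satisfy $\|f\|_2\leq1$, and let $K\geq2$ and $0<\eta\leq1$. Then
\begin{equation}\label{dec}
f=\sum_{j=1}^Mc_je(q_j)+f_\err+f_\unf,\qquad|c_j|\leq1,
\end{equation}
where the $q_j$ are quadratics, $M\leq(K/\eta)^{O(1)}$, $\|f_\err\|_1\leq1/K$, $\|f_\unf\|_\infty\leq K$ and $\|f_\unf\|_{U^3}\leq\eta$.
\end{lemma}

\begin{proof}
Let $\psi(t)$ be $t^2/2$ for $|t|\leq K$ and $K|t|-K^2/2$ otherwise. Start with $\phi=0$, so that $\E\psi(f-\phi)\leq\frac12$, and put $g:=\psi'(f-\phi)$. Then $|g|\leq K$ and $\|g\|_2\leq1$. If $\|g\|_{U^3}>\eta$, Theorem \ref{inverse} gives $q$ such that $c:=\E\,g\,e(-q)$ satisfies $(\eta/K)^{O(1)}\leq|c|\leq1$. Add $\operatorname{Re}(c\,e(q))$ to $\phi$. As $\psi'$ is $1$-Lipschitz, $\E\psi(f-\phi)$ drops by at least $|c|^2/2$. After at most $(K/\eta)^{O(1)}$ steps we may take $f_\unf:=g$, and $f_\err:=f-\phi-g$ is bounded in modulus by $\psi(f-\phi)/K$.
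\end{proof}

The next result replaces the generalised von Neumann theorem. The unspecified exponent of Theorem \ref{inverse} enters only through the number of frequencies.

\begin{proposition}\label{gvn}
Let $f_0,\dots,f_3:G\to\C$ have $L^2$ norm at most $1$, and let $0<\eta\leq1$. Suppose that $f_3$ has the form \eqref{dec}, with $M\geq1$, $\|f_\err\|_1\|f_3\|_\infty\leq\eta$ and $\|f_\unf\|_{U^3}\leq\eta$. Put $Y:=M/\eta$, and suppose that
\[ \mass_{Y^{22}}(f_1^{3q_j})\leq w,\qquad\mass_{Y^{22}}(f_2^{-3q_j})\leq w\]
for all $j$. Then $|T_G(f_0,f_1,f_2,f_3)|\leq w+O(\eta^{1/2})$.
\end{proposition}

\begin{proof}
Put $\A_{g,g'}(s,\xi):=\E_xg(x+s)\overline{g'(x)}e(-\xi x)$ and $\A_g:=\A_{g,g}$, and write $\int$ for $\E_s\sum_\xi$. Then $|\A_g|\leq\|g\|_2^2$, $\int|\A_g|^2=\|g\|_2^4$, and
\begin{equation}\label{amb}
\A_g(s,\partial q(s)+\theta)=e(q(s)-q(0))\sum_\zeta\widehat{g^q}(\zeta)\overline{\widehat{g^q}(\zeta-\theta)}e(\zeta s).
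\end{equation}
Removing $f_0$ by Cauchy--Schwarz and applying Fourier inversion, we get
\[ |T_G(f_0,\dots,f_3)|^2\leq\E_s\E_{x,h}\prod_{i=1}^3\Delta_{is}f_i(x+ih)\leq\int m\,|\A_{f_3}|,\]
where $m(s,\xi):=|\A_{f_1}(s/3,\xi)\A_{f_2}(2s/3,-2\xi)|$. Note that $m\leq1$ and $\int m\leq1$. We shall show that the last integral is at most $w^2+O(\eta)$.

Expand the first argument of $\A_{f_3,f_3}$ using \eqref{dec}. We have $|\A_{f_\err,f_3}|\leq\eta$. By the H\"older and Gowers--Cauchy--Schwarz inequalities,
\[ \int m\,|\A_{f_\unf,f_3}|\leq\Big(\int|\A_{f_\unf,f_3}|^4\Big)^{1/4}\leq\|f_\unf\|_{U^3}\|f_3\|_{U^3}\leq\eta,\]
since $\|f_3\|_{U^3}^8=\int|\A_{f_3}|^4\leq1$. Also $|\A_{e(q),f_3}(s,\partial q(s)+\theta)|=|\widehat{f_3^q}(-\theta)|$. At a cost of $3\eta$ we may therefore restrict the integral to the graphs $\{(s,\partial q_j(s)+\theta):s\in G\}$ for which $|\widehat{f_3^{q_j}}(-\theta)|\geq1/Y$. There are at most $Y^3$ of these. Relabel so that the $j$th comes from $q_j$ and $\theta_j$. Let $\Gamma_j$ be the part of it lying in no earlier graph, and put $\nu_j:=\int_{\Gamma_j}m$.

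Fix $j$ and write $g=f_3^{q_j}$. By \eqref{amb} there is $b:G\to\C$, with $\|b\|_1=\nu_j$ and $|b|\leq1$, such that
\[ \int_{\Gamma_j}m\,|\A_{f_3}|=\sum_\zeta\hat b(-\zeta)\hat g(\zeta)\overline{\hat g(\zeta-\theta_j)}.\]
By Cauchy--Schwarz, the terms in which one of the two coefficients of $g$ is smaller than $Y^{-4}$ contribute at most $2Y^{-4}$. The others contribute at most $\nu_j|\langle f_3,\phi_j\rangle|^2$, where $\phi_j$ is the $L^2$-normalised projection of $f_3$ to the span of those $e(q_j+\zeta)$ with $|\hat g(\zeta)|\geq Y^{-4}$. It remains to bound $Z:=\sum_j\nu_j|\langle f_3,\phi_j\rangle|^2$. As in the proof of Selberg's inequality,
\[ Z^2\leq\Big\|\sum_j\nu_j\langle f_3,\phi_j\rangle\phi_j\Big\|_2^2\leq Z\max_j\sum_l\nu_l|\langle\phi_j,\phi_l\rangle|.\]

Each $\phi_j$ involves at most $Y^8$ phases, so $|\langle\phi_j,\phi_l\rangle|\leq Y^8p^{-\rank(q_l-q_j)/2}$. For fixed $j$, the $l$ with $p^{\rank(q_l-q_j)}>Y^{18}$ thus contribute at most $1/Y$ to the last sum. The other $\Gamma_l$ all lie in $\{(s,\partial q_j(s)+\theta):s\in G,\ \theta\in\Theta\}$ for a set $\Theta$ of size at most $Y^{21}$. By Cauchy--Schwarz, \eqref{amb} and Parseval, their total weight $\sum\nu_l$ is at most the geometric mean of two sums
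\[ \sum_{\theta\in\Theta'}\sum_\zeta|\hat g(\zeta)|^2|\hat g(\zeta-\theta)|^2,\]
with $(g,\Theta')$ equal to $(f_1^{3q_j},\Theta)$ and $(f_2^{-3q_j},-2\Theta)$. In each sum the $\zeta$ with $|\hat g(\zeta)|^2<Y^{-22}$ contribute at most $1/Y$, and the rest contribute at most $w^2$. Hence $Z\leq w^2+2/Y$.
\end{proof}

\section{Quadratic phases and weighted frequencies}\label{kvn-sec}

From now on $f$ is as in Proposition \ref{key}. Put
\[ \lambda:=\delta^{-1-\sigma},\qquad\Lambda:=\delta^{-1-8\sigma}.\]
Let $\tau$ and $\tau_*$ be powers of $2$ with $\delta^{O(1)}\leq\tau\leq\tau_*\leq\delta^{10}$. They will be chosen in \S\ref{count-sec}.

\begin{definition}[Systems]
A \emph{system} consists of an affine subspace $W\subseteq W_0$ of codimension at most $\delta^{-1-10\sigma}$, a non-empty set $\Q$ of quadratics on $W$ modulo constants which is closed under multiplication by $F$, and a finite family $(\xi_i)_{i\in X}$ in $\dot W^*$, with repetitions allowed. We put $\mu(0):=0$ and
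\[ \mu(\xi):=\tau\,|\{i\in X:F\xi_i=F\xi\}|\quad(\xi\neq0),\qquad S_t:=\{0\}\cup\{\xi:\mu(\xi)\geq t\}.\]
For $J\subseteq X$, let $V_J$ be the span of the $\xi_i$ with $i\in J$. We write $X(t)$ for the random subset of $X$ containing each index independently with probability $t\tau$.
\end{definition}

We regard $\mu$ as a measure on $\dot W^*$. It is invariant under non-zero scalars.

\begin{theorem}[Weighted Koopman--von Neumann theorem]\label{kvn}
There is a system $(G,\Q,X)$ with the following properties. Here we choose an origin in $G$ and normalise each $q\in\Q$ to vanish there.
\begin{enumerate}
\item[(i)] $\codim G$ and $|\Q|$ are at most $\delta^{-1-9\sigma}$, $\tau|X|\ll L^2$, and $(\E_Gf)^4\geq a^4-\delta/2$.
\item[(ii)] $\rank(q-q')\geq L^2$ for distinct $q,q'\in\Q$.
\item[(iii)] $\P(\theta\in V_{X(\Lambda)})\leq1/L$ for every $\theta\neq0$.
\item[(iv)] $\sum_{q\in\Q}|\widehat{f^q}(\xi)|^2\leq\max(\tau,\mu(\xi))$ for every $\xi\neq0$.
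\item[(v)] If $u:=\sum_{q\in\Q}\sum_{\xi\in S_{\tau_*}}\widehat{f^q}(\xi)e(q+\xi)$ and $v:=f-u$, then $\|v\|_2\leq2$, and $\mass_{\delta^2/\tau_*}(v^q)\leq1/\lambda$ for every quadratic $q$ on $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a system $(W,\Q,X)$, let $E_t\in[0,1]$ be the squared norm of the projection of $f$, in $L^2(W)$, to the span of the $e(q+\xi)$ with $q\in\Q$ and $\xi\in S_t$. Define
\[ \Phi:=\frac{L^2}\delta(\E_Wf)^4+\sum_tE_t-\frac1{10}\Big(\tau|X|+\frac{\E\dim V_{X(\Lambda)}}\Lambda+\frac{\codim W}{L\Lambda}+\frac{2L|\Q|}\Lambda\Big),\]
where $t$ runs over the $O(L)$ powers of $2$ in $[\tau,2]$. Since $\Phi\to-\infty$ as $|X|\to\infty$, some system $(G,\Q,X)$ maximises $\Phi$.

Compare it with $(W_0,\{0\},\emptyset)$. As $(\E_Gf)^4\leq a^4+\delta$, the bracket is $O(L^2)$. Also $(\E_Gf)^4\geq a^4-O(\delta/L)$. This proves (i).

Next restrict the system to a uniformly random coset of a subspace of $\dot G$. The new $S_t$ contains the restriction of the old one, so the old projection of $f$ restricts to an element of the new span. Hence $E_t$ does not decrease on average. By convexity, neither does the first term of $\Phi$. The only term in the bracket that can increase is the codimension. If $\rank(q-q')<L^2$, then $q-q'$ is constant on the cosets of a subspace of codimension less than $L^2+1$. Restriction to these cosets reduces $|\Q|$ and increases $\Phi$ on average, which is impossible. This proves (ii). Restriction to the cosets of $\ker\theta$ reduces $\E\dim V_{X(\Lambda)}$ by $\P(\theta\in V_{X(\Lambda)})$, and (iii) follows in the same way.

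By (i) and (ii), if $|S|\leq\delta^{-O(1)}$ then the Gram matrix of the $e(q+\xi)$, with $q\in\Q$ and $\xi\in S$, differs negligibly from the identity. Projections to their span may therefore be computed as if they were orthonormal, with negligible error. In particular $\|v\|_2\leq2$ and
\begin{equation}\label{bessel}
\sum_{q\in\Q}\sum_{\xi\in S}|\widehat{f^q}(\xi)|^2\leq2.
\end{equation}

Adding an index to $X$ decreases no $E_t$ and costs at most $\tau/5$ in $\Phi$. In proving (iv) we may assume that $\mu(\xi)<2$, by \eqref{bessel}. Let $t\geq\tau$ be the least power of $2$ exceeding $\mu(\xi)$, and add copies of $\xi$ until $\mu(\xi)=t$. This costs at most $\frac15\max(\tau,\mu(\xi))$. Up to a negligible error, it raises $E_t$ by at least the sum in (iv). So (iv) holds.

Finally, let $q$ be any quadratic and let $|S|\leq\delta^2/\tau_*$. Add the multiples of $q$ to $\Q$, and add $\tau_*/\tau$ copies of each element of $S$ to $X$. This costs $O(L/\Lambda+\delta^2)$. Up to a negligible error, it raises $E_{\tau_*}$ by at least $\sum_{\xi\in S}|\widehat{v^q}(\xi)|^2$. This proves (v).
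\end{proof}

\section{Random subspaces}\label{random-sec}

Fix the system given by Theorem \ref{kvn}, and a set $\Sigma\supseteq S_\tau$ of at most $\delta^{-O(1)}$ frequencies. Let $B:=X(\delta^{-5\sigma}\lambda)$. Form $I$ by keeping each element of $B$ independently with probability $\delta^{5\sigma}$, so that $I$ is distributed as $X(\lambda)$. Let $x\in G$ be uniform and independent of $(B,I)$. Our random subspace is
\[ W:=x+V_I^\perp.\]

We quote two results. The first is the theorem of Frankston, Kahn, Narayanan and Park \cite[Theorem 1.1]{FKNP}, in its form for spread measures.

\begin{theorem}\label{spread}
Let $Z$ be a random subset of a finite set $X$ with $\P(J\subseteq Z)\leq\rho^{|J|}$ for all $J$. Select the elements of $X$ independently, with a probability that is at least $C\rho\log(2|X|)$, where $C$ is a suitable absolute constant. With probability at least $\frac12$, the selected set contains a possible value of $Z$.
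\end{theorem}

A function $\phi:F^m\to\C$ has \emph{degree at most $k$} if each frequency $\theta$ with $\hat\phi(\theta)\neq0$ has at most $k$ non-zero coordinates. Its $i$th \emph{influence} is $\sum_{\theta:\theta_i\neq0}|\hat\phi(\theta)|^2$.

\begin{theorem}\label{lowdeg}
Let $\phi$ have degree at most $k$.
\begin{enumerate}
\item[(i)] For $r\geq2$ we have $\|\phi\|_r\leq(C_pr)^{k/2}\|\phi\|_2$.
\item[(ii)] There is $c=c(p,k)>0$ such that, if every influence is at most $c\|\phi\|_2^2$, then $\P(|\phi|<c\|\phi\|_2)\leq\frac14$.
\end{enumerate}
\end{theorem}

Part (i) is the hypercontractive inequality \cite[Chapter 10]{OD}. Part (ii) is the invariance principle of Mossel, O'Donnell and Oleszkiewicz \cite[\S3]{MOO} combined with the Carbery--Wright inequality \cite{CW}, applied to the larger of the real and imaginary parts of $\phi$. (When the variance of that part is small compared with its mean square, Chebyshev's inequality suffices.)

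For $J\subseteq X$, let $R_J(\theta)$ be the union of all minimal sets $J'\subseteq J$ with $\theta\in V_{J'}$. It is empty if $\theta=0$ or $\theta\notin V_J$.

\begin{lemma}\label{short}
For each fixed $k\geq1$ and each $\theta$, we have $\P(|R_B(\theta)|>k)\leq\delta^{\sigma k}$.
\end{lemma}

\begin{proof}
Suppose not, and let $Z$ be $R_B(\theta)$ conditioned on having more than $k$ elements. Put $\rho:=\delta^\sigma\Lambda\tau$. Each index lies in $B$ with probability $\delta^\sigma\rho$, so $\P(J\subseteq Z)\leq\delta^{\sigma(|J|-k)}\rho^{|J|}$ for all $J$. Following \cite{ALWZ}, take a maximal $J$ with $\P(J\subseteq Z)\geq\rho^{|J|}$. Then $|J|\leq k$, and $Z\setminus J$, conditioned on $J\subseteq Z$, satisfies the hypothesis of Theorem \ref{spread}.

As $\log(2|X|)\ll L$, the set $X(\Lambda)\cup J$ contains a possible value of $Z$ with probability at least $\frac12$. That value is larger than $J$, so it includes a minimal set $J'\not\subseteq J$ with $\theta\in V_{J'}$. Write $\theta=\sum_{i\in J'}c_i\xi_i$. By minimality these $\xi_i$ are independent and the $c_i$ are non-zero. Thus $\sum_{i\in J'\setminus J}c_i\xi_i$ is a non-zero element of $V_{X(\Lambda)}\cap(F\theta+V_J)$. By Theorem \ref{kvn}(iii), such an element exists with probability at most $p^{k+1}/L<\frac12$, a contradiction.
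\end{proof}

Call the pair $(B,I)$ \emph{good} if
\begin{enumerate}
\item[(a)] $|B|\leq\delta^{-1-9\sigma}$;
\item[(b)] $|R_B(\theta)|\leq k$ for every $\theta\in\Sigma-\Sigma$;
\item[(c)] $\mu\{\theta:i\in R_I(\theta)\}\leq1/\lambda$ for every $i\in I$.
\end{enumerate}
Note that every $\xi_i$ lies in $\Sigma-\Sigma$. If $i\in B$ and $\xi_i\neq0$, then $R_B(\xi_i)$ consists of $i$ and the indices that lie with $i$ in a minimal dependent subset of $B$. In other words, it is the connected component of $i$ in the matroid of $(\xi_j)_{j\in B}$; see \cite[Chapter 4]{Ox}.

\begin{lemma}\label{good}
There is $k=O(1)$ for which $(B,I)$ is good with probability at least $1-\tau^{10}$.
\end{lemma}

\begin{proof}
Chernoff's inequality deals with (a), and Lemma \ref{short} and a union bound deal with (b). Suppose that (c) fails for $i$. Then at least $1/(p\lambda\tau)$ indices $j\in X$ satisfy $i\in R_I(\xi_j)$, and those of them that lie in $B$ belong to $R_B(\xi_i)$. Given $I$, they lie in $B$ independently, each with probability at least $\frac12\delta^{-5\sigma}\lambda\tau$. So (b) fails with conditional probability at least $\frac12$. Hence (c) is at most twice as likely to fail as (b).
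\end{proof}

Fix this $k$. For $\phi:G\to\C$ and a coset $\zeta\in G^*/V_I$, put
\[ \phi[\zeta]:=\sum_{\xi\in\zeta}\hat\phi(\xi)e(\xi x).\]
These are the Fourier coefficients of $\phi$ on $W$, with $x$ as origin. Suppose that $(B,I)$ is good and that $\hat\phi$ is supported on $\Sigma$. Choose a basis of $V_I$ among the $\xi_i$ with $i\in I$. The coordinates of any $\theta\in V_I$ in this basis are supported on $R_I(\theta)$. By (b), $\phi[\zeta]$ is therefore a character times a function of degree at most $k$ in the independent uniform variables $\xi_ix$ given by the basis. Theorem \ref{lowdeg}(i) with $r=L^2$ shows that, outside an event of negligible probability,
\begin{equation}\label{flat}
|\phi[\zeta]|^2\lesssim\sum_{\xi\in\zeta}|\hat\phi(\xi)|^2\ \text{ for all }\zeta,\quad\text{and so}\quad\|\phi\|_{L^2(W)}\lesssim\|\phi\|_{L^2(G)}.
\end{equation}

We next show that uniform functions remain uniform on $W$.

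\begin{lemma}\label{persist}
For each $\kappa\geq1$ there is $\kappa'\geq\kappa$, depending only on $\kappa$ and $\sigma$, such that the following holds for small $\delta$. Let $g:G\to\C$, and suppose either that $d=3$ and $\|g\|_\infty\leq\delta^{-20}$, or that $d=2$, $\|g\|_2\ll1$ and $\|g\|_\infty\leq\delta^{-O(1)}$. Condition on any $B$ satisfying {\rm(a)} and {\rm(b)}. If $\|g\|_{U^d(G)}\leq\delta^{\kappa'}$, then $\|g\|_{U^d(W)}\leq\delta^\kappa$ with probability at least $1-\delta^\kappa$.
\end{lemma}

It is important that $\kappa'$ depends neither on $k$ nor on the exponent in $\delta^{-O(1)}$.

\begin{proof}
For subspaces $H_1,\dots,H_d$ of $G^*$, let
\[ N(H_1,\dots,H_d):=\E_{y\in G}\E_{h_l\in H_l^\perp}\Delta_{h_1}\cdots\Delta_{h_d}g(y)=\sum_{\theta\in H_1}c(\theta),\]
where $c(\theta):=\E_{h_2,\dots,h_d}|(\Delta_{h_2}\cdots\Delta_{h_d}g)^\wedge(\theta)|^2$, with $h_l\in H_l^\perp$. Thus $N$ is symmetric, non-negative and increasing in each argument. Moreover $c(\theta)\leq c(0)$, because $c$ is the Fourier transform of the non-negative function $h\mapsto\E\Delta_{h_2}\cdots\Delta_{h_d}\Delta_hg(y)$.

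By (b), $V_B=U_1\oplus\dots\oplus U_m$, where each $U_j$ is spanned by a component with at most $k$ elements. For $\theta\in V_B$, let $|\theta|$ be the number of its non-zero parts in this decomposition. Let $n(t_1,\dots,t_d)$ be the mean of $N$ when the $H_l$ are independent and $H_l$ is a sum of spaces $U_j$, each included independently with probability $t_l$. Put $s:=\delta^\sigma$. The components meet $I$ independently, each with probability at most $k\delta^{5\sigma}\leq s^3$. When every $t_l=s$ we can therefore arrange that $V_I\subseteq H_1\cap\dots\cap H_d$, and so
\[ \E\|g\|_{U^d(W)}^{2^d}=\E N(V_I,\dots,V_I)\leq n(s,\dots,s).\]

We claim that $n\leq\delta^{-160}$ on $[0,s^{1/2}]^d$. This is trivial for $d=3$. For $d=2$, put $\phi:=|g|^2$. Replacing both $H_l$ by their sum, and bounding the $U^2$ norm on each coset by the $L^2$ norm, gives
\[ n\leq\sum_{\theta\in V_B}(2s^{1/2})^{|\theta|}|\hat\phi(\theta)|^2.\]
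For a large constant $\ell$, the terms with $|\theta|>\ell$ contribute at most $1$. Let $\phi_\ell$ be the part of the Fourier expansion of $\phi$ with $\theta\in V_B$ and $|\theta|\leq\ell$. It has degree at most $k\ell$, so by Theorem \ref{lowdeg}(i),
\[ \|\phi_\ell\|_2^2\leq\|\phi\|_{L/(L-1)}\|\phi_\ell\|_L\lesssim\|\phi_\ell\|_2.\]
Hence $n\lesssim1$, and the claim follows.

Now $n(t_1,\dots,t_d)=\sum_{\theta\in V_B}t_1^{|\theta|}\E c(\theta)$, and at most $(1+mp^k)^\ell\leq\delta^{-2\ell}$ frequencies have $|\theta|\leq\ell$. Comparing $t_1=s$ with $t_1=s^{1/2}$ for the other frequencies, we find that
\[ n(s,t_2,\dots,t_d)\leq s^{\ell/2}\delta^{-160}+\delta^{-2\ell}n(0,t_2,\dots,t_d)\]
for every $\ell$ and all $t_2,\dots,t_d\leq s$. Apply this to each argument in turn, choosing each $\ell$ large in terms of $\kappa$, $\sigma$ and the previous choices. Since $n(0,\dots,0)=\|g\|_{U^d(G)}^{2^d}$, we obtain $n(s,\dots,s)\leq\delta^{9\kappa}$ for a suitable $\kappa'$. Markov's inequality completes the proof.
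\end{proof}

Finally we record a resampling inequality, a discrete form of Mecke's formula. If $\Xi(V,\xi)\geq0$ is unchanged when $\xi$ is multiplied by a non-zero scalar, then
\begin{equation}\label{mecke}
\E\sum_{\xi\notin V_I}\mu(\xi)\Xi(V_I,\xi)\leq\frac p\lambda\,\E\sum_{i\in I:\,\xi_i\notin V_{I\setminus i}}\Xi(V_{I\setminus i},\xi_i).
\end{equation}
Indeed, the left side is $(p-1)\tau\sum_{i\in X}\E1_{\xi_i\notin V_I}\Xi(V_I,\xi_i)$. The condition $\xi_i\notin V_I$ forces $I=I\setminus i$. The event $i\in I$ has probability $\lambda\tau$ and is independent of $I\setminus i$, and \eqref{mecke} follows.

\section{Counting progressions on a random subspace}\label{count-sec}

We now prove Proposition \ref{key}. A prime on an exponent refers to the map $\kappa\mapsto\kappa'$ of Lemma \ref{persist}.

\emph{Choice of parameters.} Let $\kappa_0:=10$. Let $M=\delta^{-O(1)}$ be an integer bounding the number of phases in Lemma \ref{decomp} for $K=\delta^{-20}$ and $\eta=\delta^{\kappa_0'}$, and put $M_1:=(M/\delta^9)^{22}$. Choose, in this order, a constant $\kappa_1$, a power of two $\tau_*$, a constant $\kappa_2$ and a power of two $\tau$, so that
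\[ \delta^{\kappa_1}\leq\delta^{20}/M_1,\qquad\tau_*\asymp\delta^{4\kappa_1'+10},\qquad\delta^{\kappa_2}\leq\tau_*^5,\qquad\tau\asymp\delta^{4\kappa_2'+10}.\]
These choices do not depend on $f$. Apply Theorem \ref{kvn}, and then decompose $f$ on $G$ as in \eqref{dec}, with the above $K$ and $\eta$.

For $q\in\Q$, let $g_q$ and $g_q^*$ be the parts of $f^q$ with frequencies in $S_\tau$ and $S_{\tau_*}$ respectively, and put $g_q^\circ:=g_q-g_q^*$. Then $u=\sum_qg_q^*e(q)$. For each $q=\pm3q_j$, write $v^q=v_q^\sharp+v_q^\flat$, where $v_q^\sharp$ consists of the $\lfloor\delta^2/\tau_*\rfloor$ largest terms in the Fourier expansion. Let $\Sigma$ be the union of $S_\tau$ and the Fourier supports of the $v_q^\sharp$, and let $W$ be as in \S\ref{random-sec}.

Let $\mathcal E$ be the event that all of the following hold.
\begin{enumerate}
\item[(E1)] $(B,I)$ is good, and \eqref{flat} holds for all the $g_q$, $g_q^*$, $g_q^\circ$ and $v_q^\sharp$.
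\item[(E2)] $\|f_\err\|_{L^1(W)}$ and $\|f_\unf\|_{U^3(W)}$ are at most $\delta^{10}$.
\item[(E3)] All the $v_q^\flat$ and $g_q^\circ$ have $U^2(W)$ norm at most $\delta^{\kappa_1}$.
\item[(E4)] For $q\in\Q$, both $f^q-g_q$ and $v^q-g_q^\circ$ have $U^2(W)$ norm at most $\delta^{\kappa_2}$.
\end{enumerate}
Condition (E1) fails with probability $O(\tau^{10})$. On $G$, the functions in (E3) and (E4) have $L^2$ norm $O(1)$ and supremum at most $\delta^{-O(1)}$. Their squared Fourier coefficients are $O(\tau_*/\delta^2)$ in (E3) and $O(\tau)$ in (E4). This follows from the definition of $v_q^\flat$ and from Theorem \ref{kvn}(iv), together with (ii) and the identity
\[ v^q-g_q^\circ=f^q-g_q-\sum_{q'\neq q}g_{q'}^*e(q'-q).\]
So Lemma \ref{persist} applies to all of them, and also to $f_\unf$. Using Markov's inequality for $f_\err$, we get $\P(\mathcal E)=1-O(\delta^{10})$. On $\mathcal E$, the codimension of $W$ in $W_0$ is at most $\delta^{-1-10\sigma}$, and so $\|f\|_{L^2(W)}\leq1$.

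\emph{Removing the remainder.} Assume that $\mathcal E$ holds, and write
\begin{equation}\label{split}
T_W(f)=T_W(f,u,f,f)+T_W(f,v,u,f)+T_W(f,v,v,f).
\end{equation}
By \eqref{flat} and \eqref{bessel}, $\|u\|_{L^2(W)}\lesssim|\Q|^{1/2}$, and so $\|\delta v\|_{L^2(W)}\leq1$. For $q=\pm3q_j$, Theorem \ref{kvn}(v) gives
\[ \mass_{M_1}(v^q|_W)\leq2\|v_q^\sharp\|_{L^2(W)}^2+2M_1\|v_q^\flat\|_{U^2(W)}^2\lesssim1/\lambda.\]
Proposition \ref{gvn}, applied on $W$ to $(f,\delta v,\delta v,f)$ with $\eta=\delta^9$, now shows that $|T_W(f,v,v,f)|\lesssim1/\lambda$.

In the other two terms of \eqref{split}, expand $u$ and use \eqref{twist}. They become
\[ \sum_{q\in\Q}\big(T_W(f^q,g^*_{-3q},f^{3q},f^{-q})+T_W(f^q,v^{-3q},g^*_{3q},f^{-q})\big).\]
Replace each $f^q$ by $g_q$ and each $v^q$ by $g_q^\circ$, one at a time. The Fourier $\ell^1$ norms of the $g_q^*$ have sum at most $|\Q||S_{\tau_*}|^{1/2}\leq1/\tau_*$, and do not increase on restriction to $W$. Every function involved has $L^2(W)$ norm at most $1/\tau_*$. By \eqref{u2} and (E4), the total error is $O(\tau_*^2)$. Therefore
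\begin{equation}\label{model}
T_W(f)=\sum_{q\in\Q}\big(T_W(g_q,g_{-3q},g_{3q},g_{-q})-T_W(g_q,g^\circ_{-3q},g^\circ_{3q},g_{-q})\big)+O(L^{O(1)}/\lambda).
\end{equation}

\emph{Three types of progression.} For $\zeta\in G^*/V_I$, put $P_q(\zeta):=\sum_{\xi\in\zeta}|\hat g_q(\xi)|^2$. By \eqref{bessel} and Theorem \ref{kvn}(iv),
\begin{equation}\label{dom}
\sum_qP_q(0)\leq2,\qquad\sum_qP_q(\zeta)\leq\mu(\zeta)\quad(\zeta\neq0).
\end{equation}
Define the non-negative random variables
\begin{align*}
Z_1&:=\sum_q|g_q[0]|^2|g_{3q}[0]|^2,\\
Z_2&:=\sum_qP_q(0)P_{3q}(0)-(\E_Gf)^4,\\
Z_3&:=\sum_{\zeta\neq0}\mu(\zeta)\sum_{b\in\{3,1/3\}}\sum_qP_q(0)\sum_{c\in F^\times}P_{bq}(c\zeta),\\
Z_4&:=\sum_{\zeta\neq0}\mu(\zeta)\sum_{c\in F^\times}\sum_{\omega\in G^*/V_I}\min\big(\mu(\omega),\mu(\omega+c\zeta)\big).
\end{align*}
Expand \eqref{model} by \eqref{fourier}. A progression $(\zeta_0,\dots,\zeta_3)$ in $G^*/V_I$ has four zero terms, one, or none.

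The zero progression contributes $Z_1-\sum_q|g_q[0]|^2|g^\circ_{3q}[0]|^2$, because $g_{-q}=\overline{g_q}$ and $g^\circ_{-q}=\overline{g^\circ_q}$. By (E1) and (E3), this is $Z_1-O(\delta^{10})$. For the other progressions we use \eqref{flat}, which gives $|g_q[\zeta]|,|g_q^\circ[\zeta]|\lesssim P_q(\zeta)^{1/2}$.

Suppose that exactly one term is zero. The other three are then fixed non-zero multiples of one another. Pair the factors indexed by $q$ and $3q$, and those indexed by $-3q$ and $-q$. Cauchy--Schwarz in $q$ and \eqref{dom} bound the total contribution by
\[ \lesssim\sum_{b\in\{3,1/3\}}\sum_{\zeta\neq0}\mu(\zeta)\Big(\sum_qP_q(0)P_{bq}(\zeta)\Big)^{1/2}\lesssim Z_3^{1/2},\]
where the last step uses $\mu(G^*)\ll L^2$.

If no term is zero, then H\"older's inequality and \eqref{dom} show that the sum over $q$ is $\lesssim\prod_i\mu(\zeta_i)^{1/2}$. Let $i,j,l$ index the three largest of the four measures, in decreasing order. The product is at most $\mu(\zeta_i)\min(\mu(\zeta_j),\mu(\zeta_l))$. The pair $(\zeta_i,\zeta_j)$ determines the progression, and $\zeta_l$ is a non-zero multiple of $\zeta_j+c\zeta_i$ for some $c\in F^\times$. These progressions therefore contribute $\lesssim Z_4$. We have shown that, on $\mathcal E$,
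\begin{equation}\label{lowerT}
T_W(f)\geq Z_1-L^{O(1)}\big(Z_3^{1/2}+Z_4+1/\lambda\big).
\end{equation}

\emph{Averaging.} It remains to compare the means of these variables.

\begin{lemma}\label{means}
There is a constant $c_1>0$ such that
\[ \E Z_1\geq(\E_Gf)^4+c_1\E Z_2-O(1/\lambda),\qquad\E Z_3\ll(\E Z_2+\tau)/\lambda,\qquad\E Z_4\lesssim1/\lambda.\]
\end{lemma}

\begin{proof}
Fix a good pair $(B,I)$. As a function of $x$, each $g_q[0]$ has degree at most $k$ and mean square $P_q(0)$. By (c) and Theorem \ref{kvn}(iv), its influences are at most $1/\lambda$. Let $c\leq1$ be as in Theorem \ref{lowdeg}(ii). If $P_q(0)$ and $P_{3q}(0)$ are both at least $1/(c\lambda)$, that theorem gives
\[ \E_x|g_q[0]|^2|g_{3q}[0]|^2\geq\tfrac12c^4P_q(0)P_{3q}(0).\]
By \eqref{dom}, the products $P_q(0)P_{3q}(0)$ for the remaining $q$ have sum $O(1/\lambda)$. For $q=0$ we use instead the bound $\E_x|g_0[0]|^4\geq P_0(0)^2\geq(\E_Gf)^4$. Together with Lemma \ref{good}, this proves the first estimate, with $c_1=c^4/2$.

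For the other two estimates we use \eqref{mecke}. In both cases the sum over $i$ is always at most $\tau^{-2}$, so pairs that are not good contribute at most $\tau^8$ to its mean. Suppose then that $(B,I)$ is good. If $\theta\in V_I\setminus V_{I\setminus i}$, then $i\in R_I(\theta)$. For a given $\theta\in\Sigma-\Sigma$ this happens for at most $k$ values of $i$, and for $\theta=0$ it never happens.

For $Z_3$, the $i$th summand in \eqref{mecke} is at most
\[ \sum_{b\in\{3,1/3\}}\sum_qP_q(0)\sum_{\theta\in V_I\setminus V_{I\setminus i}}|\hat g_{bq}(\theta)|^2.\]
The sum over $i$ is thus at most
\[ 2k\Big(\sum_{q\neq0}P_q(0)P_{3q}(0)+P_0(0)\big(P_0(0)-(\E_Gf)^2\big)\Big)\leq2kZ_2.\]

For $Z_4$, choose a point $\theta_\zeta\in\zeta\cap S_\tau$ in each coset $\zeta$ of $V_I$ that meets $S_\tau$. If $\xi_i\notin V_{I\setminus i}$, then $\zeta$ splits into $p$ cosets of $V_{I\setminus i}$, and of any two of these at least one misses $\theta_\zeta$. So the $i$th summand is at most
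\[ 2p\sum_\zeta\mu\{\theta\in\zeta:\theta-\theta_\zeta\notin V_{I\setminus i}\}.\]
The sum over $i$ is at most $2pk\,\mu(G^*)\lesssim1$.
\end{proof}

We always have $Z_1\leq|\Q||S_\tau|^2\leq\tau^{-3}$, and $Z_1\lesssim1$ when (E1) holds. Hence $\E1_{\mathcal E^c}Z_1\lesssim\delta^{10}$. Averaging \eqref{lowerT} and using Lemma \ref{means}, we obtain
\begin{align*}
\E1_{\mathcal E}T_W(f)&\geq(\E_Gf)^4+c_1\E Z_2-L^{O(1)}\big((\E Z_2/\lambda)^{1/2}+1/\lambda\big)\\
&\geq(\E_Gf)^4-L^{O(1)}/\lambda,
\end{align*}
the last step by the inequality of the arithmetic and geometric means. Since $\lambda=\delta^{-1-\sigma}$ and $(\E_Gf)^4\geq a^4-\delta/2$, this is at least $a^4-\delta$ for small $\delta$. As $T_W(f)\geq0$, some outcome in $\mathcal E$ has $T_W(f)\geq a^4-\delta$. This proves Proposition \ref{key}, and with it Theorem \ref{main}.

\appendix

\section{The lower bound}\label{lower-sec}

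Here we prove Theorem \ref{lower}. Gowers \cite{Gow} multiplied a function with a negative count of progressions by quadratic phases, in order to build a uniform set with too few progressions. We superpose many independent perturbations of this kind, so that a subspace of small codimension can disable only a few of them. Fox and Pham \cite{FP} use many small perturbations in a related way for popular differences.

Write $\chi(t):=\operatorname{Re}e(t)$, and for $y,u\in F$ put
\[ \gamma(y,u):=\tfrac14\big(\chi(u)-\chi(u+3y)+\chi(3(u+y))+\chi(3(u+2y))\big).\]
Then $|\gamma|\leq1$ and $\E_u\gamma(y,u)=0$ for every $y$. Let
\[ t(y,h):=\E_{u_0-3u_1+3u_2-u_3=0}\prod_{l=0}^3\gamma(y+lh,u_l).\]

\begin{lemma}\label{gadget}
We have $\E_{y,h}t(y,h)\leq-2^{-10}$.
\end{lemma}

\begin{proof}
Expand $\gamma$ in the characters $e(b(u+\zeta y))$. Either $b=\pm1$ and $\zeta\in\{0,3\}$, or $b=\pm3$ and $\zeta\in\{1,2\}$. The coefficient is $-\frac18$ when $\zeta=3$ and $\frac18$ otherwise. A product of four characters survives the averaging exactly when $(b_0,\dots,b_3)=(b,-3b,3b,-b)$ and $(\zeta_0,\dots,\zeta_3)$ is a progression. Two of the $\zeta_l$ then lie in $\{0,3\}$ and two in $\{1,2\}$. The progression is therefore non-constant, its terms are distinct, and it contributes $-8^{-4}$. Taking $b=\pm1$, with the progression $(0,1,2,3)$ or its reverse, gives four such terms.
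\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $J:=\lfloor2^{-17}\alpha^4/\eps\rfloor\geq2^{13}$ and let $n\to\infty$. Write points of $F^n$ as $(y,z)$ with $y\in F^J$. Divide the coordinates of $z$ into $J$ blocks of nearly equal size, and let $Q_j(z)$ be the sum of the squares of the coordinates in the $j$th block. Define
\[ f(y,z):=\alpha+\frac\alpha2\operatorname{Im}\prod_{j=1}^J\big(1+iJ^{-1/2}\gamma(y_j,Q_j(z))\big).\]
The product has modulus at most $(1+1/J)^{J/2}<2$, so $0\leq f\leq1$. By the Gauss sum bound, $\E f=\alpha+o(1)$.

Let $W$ have codimension at most $2^{-12}J$, and choose $(y,z)\in W$ and $(h,h')\in\dot W$ uniformly. A combination $\sum_{j,l}b_{jl}Q_j(z+lh')$ has rank at least $n/J-O(J)$ on $W\times\dot W$, unless every $(b_{j0},\dots,b_{j3})$ is a multiple of $(1,-3,3,-1)$. Up to an error $o(1)$ that is uniform in $W$, the $J$ quadruples $(Q_j(z+lh'))_{l=0}^3$ are therefore uniform on the hyperplane $u_0-3u_1+3u_2-u_3=0$, and independent of one another and of $(y,h)$.

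Any three coordinates on that hyperplane are independent. So, when the four copies of $f$ are expanded, a term survives only if each $j$ occurs in all four factors or in none. This gives
\[ T_W(f)=\alpha^4+\frac{\alpha^4}{16}\sum_{\substack{K\subseteq\{1,\dots,J\}\\|K|\text{ odd}}}J^{-2|K|}\,\E\prod_{j\in K}t(y_j,h_j)+o(1).\]
At most $2^{-12}J$ of the coordinates $y_j$ are constant on $W$. For each of the others, $(y_j,h_j)$ is uniform on $F^2$. By Lemma \ref{gadget}, the singletons contribute at most $-2^{-11}/J$ to the sum. The larger sets contribute at most $\sum_{r\geq3}J^{-r}/r!\leq J^{-3}$. Hence
\[ T_W(f)\leq\alpha^4-2^{-16}\alpha^4/J+o(1)\leq\alpha^4-2\eps+o(1).\]

Now put each point into $A$ independently, with probability given by $f$. Then $\E T_W(1_A)=T_W(f)+O(1/|W|)$, and changing one point changes $T_W(1_A)$ by at most $4/|W|$. There are only $p^{O(Jn)}$ subspaces to consider. By the bounded differences inequality, with probability $1-o(1)$ we have $T_W(1_A)=T_W(f)+o(1)$ for all of them, and $A$ has density $\alpha+o(1)$. After adding $o(p^n)$ points, $A$ has density at least $\alpha$, and $T_W(1_A)<\alpha^4-\eps$ whenever $\codim W\leq2^{-12}J$. Since $2^{-12}J\geq2^{-30}\alpha^4/\eps$, the theorem follows.
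\end{proof}

\end{document}
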